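\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\bs}{\bar\sigma}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ov}{ov}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\title{The Critical Number of Communities\\ in the Mixed Membership Block Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
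Hopkins and Steurer (2017) gave an efficient algorithm for the sparse mixed membership block model with $k$ communities, overlap parameter $\alpha$, bias $\eps$ and average degree $d$. It works above the Kesten--Stigum bound $\eps^2d=k^2(\alpha+1)^2$, which they conjectured to be the computational threshold.

We determine when this bound is the information-theoretic threshold. For every $0<\eps\le1$ this happens if and only if
\[
k\le 4+\frac{\alpha^2}{2(\alpha+1)}.
\]
Under this condition, which includes the case of equality, no estimator succeeds at or below the bound. When the condition fails, recovery is possible strictly below the bound for every nonzero bias.

The proof combines a Stein identity for the Dirichlet distribution with an entropy inequality that forces posterior beliefs to be positively skewed. It uses no numerical computation.
\end{abstract}

\section{Introduction}

This paper determines how much overlap between communities is needed for the Kesten--Stigum bound to be the true threshold for community detection.

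The mixed membership block model of Airoldi, Blei, Fienberg and Xing \cite{ABFX} is the standard model of a network whose vertices belong to several communities at once. Provable algorithms were given in \cite{AGHK} for growing degrees. We consider constant average degree, in the parametrization of \cite{HS}.

\begin{defn}\label{def:model}
(\textit{The mixed membership block model}) Fix $k\ge2$, $\alpha>0$, $d>0$ and a nonzero $\eps\in[-\frac{k}{k-1},k]$. Let $\Dir$ be the Dirichlet distribution with parameters $(\frac\alpha k,\dots,\frac\alpha k)$ on the probability simplex $\Delta\subset\R^k$, and let
\[
f(\sig,\sig')=1+\eps\Big(\sig\cdot\sig'-\frac1k\Big).
\]
Draw $\sig_1,\dots,\sig_n$ independently from $\Dir$. The graph $G$ contains each edge $\{i,j\}$ independently with probability $\frac dn f(\sig_i,\sig_j)$.
\end{defn}

The model is assortative if $\eps>0$ and disassortative if $\eps<0$. We write
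\[
\theta=\frac{\eps}{k},\qquad \la=\frac{\eps}{k(\alpha+1)}.
\]
Then $\la$ is the nontrivial eigenvalue of the kernel $f$, and $d\la^2=1$ is the \textit{Kesten--Stigum} (KS) bound \cite{KS}.

The limit $\alpha\to0$ is the ordinary block model. There, Decelle, Krzakala, Moore and Zdeborov\'a \cite{DKMZ} predicted that in the assortative case the KS bound is the information-theoretic threshold exactly when $k\le4$. Sharpness was proved for $k=2$ by Mossel, Neeman and Sly \cite{MNS}, and for $k=3,4$ and large degree by Mossel, Sly and Sohn \cite{MSS}. Recent preprints remove the degree condition for $k=3$ \cite{OAI3} and, with computer assistance, for the assortative broadcast model with $k=4$ \cite{OAI4}. For $k\ge5$ the bound is not sharp on regular trees \cite{Sly}, and regimes where it is not sharp on graphs are given in \cite{BMNN,AS}.

For $\alpha>0$, Hopkins and Steurer \cite{HS} gave a polynomial time algorithm that recovers the memberships better than chance when $d\la^2>1$. They conjectured that this is the computational threshold. Their work leaves the following question open.

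\begin{question}\label{q}
For which $k$ and $\alpha$ is recovery information-theoretically impossible whenever $d\la^2\le1$?
\end{question}

We know of no earlier result that identifies the information-theoretic threshold for any $k\ge3$ and $\alpha>0$. The labels are continuous, so posterior distributions are infinite dimensional. Also, every value of $k$ has to be treated, whereas the sharpness proofs in \cite{MSS,OAI4} verify inequalities for one small value of $k$ by computer.

\subsection{Main results for the block model}

\begin{defn}\label{def:recovery}
The overlap of an estimator $\hat\sig=\hat\sig(G)\in\Delta^n$, which may be randomized, is
\[
\ov(\hat\sig)=\max_{\Pi}\frac1n\sum_{i=1}^n(\Pi\sig_i)\cdot\hat\sig_i-\frac1k,
\]
where $\Pi$ ranges over $k\times k$ permutation matrices. \textit{Weak recovery is possible} if some estimator has $\limsup_n\E\ov(\hat\sig)>0$. Let $d_*$ be the infimum of the degrees $d$ at which this holds.
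\end{defn}

The parameters are known to the estimator, and its running time is unrestricted. The answer to Question~\ref{q} is governed by
\[
k_c(\alpha)=4+\frac{\alpha^2}{2(\alpha+1)}.
\]

\begin{thm}\label{thm:main}
Let $k\ge2$ and $\alpha>0$.
\begin{enumerate}
\item[I.] If $k\le k_c(\alpha)$, $0<\eps\le1$ and $d\la^2\le1$, then weak recovery is impossible. If $k<k_c(\alpha)$, there is $\eps_0=\eps_0(k,\alpha)>0$ such that the same holds for $-\eps_0\le\eps<0$.
\item[II.] If $k>k_c(\alpha)$, then for every $\eps$ in Definition~\ref{def:model}, weak recovery is possible at some $d<\la^{-2}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
For $0<\eps\le1$, we have $d_*=\la^{-2}$ if and only if $k\le k_c(\alpha)$.
\end{cor}

We make three remarks.
\begin{itemize}
\item The restriction $|\eps|\le1$ is an explicit degree condition. It follows from $d\la^2\le1$ as soon as $d\ge k^2(\alpha+1)^2$.
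\item Under part I the algorithm of \cite{HS} reaches the information-theoretic threshold, so the conjecture of Hopkins and Steurer holds unconditionally there. Under part II their conjecture would imply a statistical-computational gap.
\item For $k\ge4$ the condition $k\le k_c(\alpha)$ reads $\alpha\ge k-4+\sqrt{(k-2)(k-4)}$. For memberships uniform on the simplex ($\alpha=k$) it holds exactly when $k\le7$. If $\alpha\ge2k$ it holds for every $k$.
\end{itemize}

\subsection{Main results for the broadcast model}

\begin{defn}
(\textit{The Dirichlet broadcast model}) Let $T$ be a Galton--Watson tree with Poisson$(d)$ offspring and root $o$. Draw $\sig_o$ from $\Dir$. Given the label $\sig$ of a vertex, its children receive independent labels with law $f(\sig,\sig')\Dir(d\sig')$.
\end{defn}

Put $\bs=(\frac1k,\dots,\frac1k)$. Let $\mathcal F_\ell$ be generated by the first $\ell$ generations of $T$ and the labels at depth $\ell$. The \textit{magnetization} is
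\begin{equation}\label{eq:mag}
g_\ell=\frac{\E\,\big|\E[\sig_o\mid\mathcal F_\ell]-\bs\big|^2}{\E|\sig_o-\bs|^2}\in[0,1].
\end{equation}
We say that there is \textit{nonreconstruction} if $g_\ell\to0$.

\begin{thm}\label{thm:tree}
Under either set of hypotheses in part I of Theorem~\ref{thm:main}, there is nonreconstruction.
\end{thm}

For the converse we add side information of strength $h>0$. Each vertex reveals a Poisson$(h)$ number of independent samples from its label, viewed as a distribution on $\{1,\dots,k\}$. Define $g_\ell(d,h)$ by \eqref{eq:mag}, where $\mathcal F_\ell$ is now generated by the first $\ell$ generations and the samples at depths less than $\ell$. No labels are observed. This sequence increases to a limit $g_\infty(d,h)$.

\begin{thm}\label{thm:side}
For all $h>0$ we have $g_\infty(d,h)\ge1-(d\la^2)^{-1}$. If $k>k_c(\alpha)$, there is also $c=c(k,\alpha,\eps)\in(0,1)$ such that
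\[
g_\infty(d,h)\ge c\qquad\text{whenever}\qquad 0<h\le c\quad\text{and}\quad 1-c\sqrt h\le d\la^2\le1 .
\]
\end{thm}

\noindent\textit{Open problems.} Some cases are not covered by our results.
\begin{itemize}
\item We do not prove part I for $1<\eps\le k$, where the KS degree is below $k^2(\alpha+1)^2$. Does it still hold?
\item In the disassortative case, what happens when $k=k_c(\alpha)$, and how large can $\eps_0$ be? In the limit $\alpha=0$ with $k=4$, some restriction on $\eps$ is necessary \cite{AS}.
\item What is the value of $d_*$ when $k>k_c(\alpha)$?
\end{itemize}

\section{Proof overview}

We first reduce the results on graphs to those on trees, and then describe the analysis on trees.

\subsection{From the broadcast model to the block model}

The following two statements are proved in Section~\ref{sec:graph}.

\begin{thm}\label{thm:transfer1}
Nonreconstruction implies that weak recovery is impossible for the same parameters.
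\end{thm}

\begin{thm}\label{thm:transfer2}
There is $C=C(k,\alpha,\eps)$ with the following property. If $\int_0^{d_1}g_\infty(d,h)^2\,dd>Ch$ for some $d_1,h>0$, then weak recovery is possible at some degree less than $d_1$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Part I follows from Theorems~\ref{thm:tree} and~\ref{thm:transfer1}. For part II take $d_1=\la^{-2}$. By Theorem~\ref{thm:side}, the integral in Theorem~\ref{thm:transfer2} is at least $c^3\la^{-2}\sqrt h$, which exceeds $Ch$ for small $h$.

If $d_1>\la^{-2}$, the first bound in Theorem~\ref{thm:side} keeps the integral away from zero as $h\to0$. Hence $d_*\le\la^{-2}$ for all parameters, and the corollary follows.
\end{proof}

\subsection{Analysis of the broadcast model}

One step of belief propagation turns messages of magnetization $g_{\rm in}$ into a signal of strength $s=d\la^2g_{\rm in}$ about the parent. When the messages have small higher moments, the resulting magnetization is
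\begin{equation}\label{eq:heur}
g\approx s+(K-1)s^2,\qquad K=\frac{2(k-2)(\alpha+1)}{(\alpha+2)^2}.
\end{equation}
Note that $K>1$ if and only if $k>k_c(\alpha)$. Expansions of this type are used in physics to predict the order of a transition \cite{LKZ,RSZ}, and were made rigorous for the Potts model in \cite{Sly,MSS}. In Section~\ref{sec:expansion} we prove the lower bound in \eqref{eq:heur} and deduce Theorem~\ref{thm:side}. As in \cite{MSS}, higher moments are controlled a priori because they contract with additional powers of $\la$.

The expansion cannot give Theorem~\ref{thm:tree}. It applies only for small $s$, and its quadratic term vanishes when $k=k_c(\alpha)$. In Section~\ref{sec:nonrec} we instead prove that $g<s$ whenever the incoming messages have a nontrivial fixed-point law. There are three steps.
\begin{enumerate}
\item We vary the intensity of the observations and go to a point where $g/s$ is largest. There the Stein identity for the Dirichlet distribution determines five of the six inner products among three explicit vectors. The Cauchy--Schwarz inequality then gives a contradiction, provided the sixth is small enough.
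\item The sixth inner product involves third and fourth moments of beliefs. It is small enough if the beliefs have sufficiently positive skewness.
\item The required skewness holds whenever $g\ge s$. This follows from a subadditivity property of the symmetrized entropy, which is again a consequence of the Stein identity.
\end{enumerate}
Symmetrized entropy was applied to reconstruction by Formentin and K\"ulske \cite{FK}. A skewness constraint, given by an explicit polynomial, is also central to the four-state proof in \cite{OAI4}.

\medskip
\noindent\textbf{Notation.} We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the Frobenius norm. Let
\[
a_0=\frac1{k(\alpha+1)},\qquad P=I-\frac1k\mathbf1\mathbf1^{\sf T},\qquad \Lambda(p)=\diag(p)-pp^{\sf T}.
\]
The covariance matrix of $\Dir$ is $a_0P$. Let $\mathcal K=\{k(p-\bs):p\in\Delta\}$, the set of vectors with sum zero and all entries at least $-1$. For $v\in\mathcal K$ put
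\[
\av{\phi(v)}=\frac1k\sum_{a}\phi(v_a),\qquad j(v)=\av{v\log(1+v)}\in[0,\infty].
\]
A measure or random vector is \textit{symmetric} if it is invariant under permutations of the coordinates. Constants $C$ may change from line to line.

\section{Basic identities and a priori estimates}

\subsection{Poisson experiments}

Let $\Xi$ be a finite symmetric measure on $\mathcal K$. Then $\int\eta\,\Xi(d\eta)=0$ and $\int\eta\eta^{\sf T}\,\Xi(d\eta)=tP$ for some $t=t(\Xi)\ge0$.

In the \textit{experiment} $\Xi$, we draw $\sig$ from $\Dir$ and observe a Poisson process $Y$ with intensity $(1+\sig\cdot\eta)\,\Xi(d\eta)$. The total intensity does not depend on $\sig$. The posterior density with respect to $\Dir$ is therefore proportional to
\[
L(\sig)=\prod_{\eta\in Y}(1+\sig\cdot\eta).
\]
We set
\[
p=\E[\sig\mid Y],\quad \delta=p-\bs,\quad u=k\delta,\quad x=\E|\delta|^2,\quad g=\frac{x}{(k-1)a_0},\quad s=a_0t,
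\]
and call $u$ the \textit{output}. It is symmetric, and
\begin{equation}\label{eq:norm}
\E\av{u^2}=\frac{(k-1)g}{\alpha+1},\qquad \int\av{\eta^2}\,\Xi(d\eta)=(k-1)(\alpha+1)s .
\end{equation}
Let $U$ be the uniform distribution on the $k$ vectors $ke_a-\mathbf1$.

\begin{lemma}\label{lem:fixed}
Consider either observation scheme on the tree, with $h=0$ when labels are observed. Then $v_\ell=k(\E[\sig_o\mid\mathcal F_\ell]-\bs)$ converges almost surely to a symmetric vector $v$. The output of the experiment
\[
\Xi=d\,\Law(\theta v)+hU
\]
has the law of $v$. For this experiment, $g$ is the limiting magnetization and $s=d\la^2g+h/(\alpha+1)$.
\end{lemma}

\begin{proof}
With side information, $v_\ell$ is a bounded martingale. With observed labels it is a backward martingale, because by the Markov property we may add the whole tree and all deeper labels to $\mathcal F_\ell$. This gives convergence.

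Consider the data below a child of the root, and let $v_\ell$ be the corresponding message. Given $\sig_o=\sig$, the likelihood of these data relative to their unconditional law is $1+\theta\,\sig\cdot v_\ell$, because $f$ is affine in each argument. A sample equal to $a$ has relative likelihood $k\sig_a=1+\sig\cdot(ke_a-\mathbf1)$. Hence $v_{\ell+1}$ is distributed as the output of $d\Law(\theta v_\ell)+hU$.

For a fixed number of points, $p$ is a continuous function of the points, since $L>0$ in the interior of $\Delta$. The total mass is $d+h$ for every $\ell$, so we can pass to the weak limit. The formula for $s$ follows from \eqref{eq:norm}.
\end{proof}

Let $A=\operatorname{Cov}(\sig\mid Y)$ and $B=\E[\Lambda(\sig)\mid Y]$, so that $A+B=\Lambda(p)$. By Bayes' rule, adding a point $\eta$ to $Y$ changes $p$ into
\begin{equation}\label{eq:update}
p^\eta=p+\frac{A\eta}{1+p\cdot\eta}.
\end{equation}

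\begin{lemma}\label{lem:id}
Let $\phi(Y)\in\R^k$ be bounded by a polynomial in the number of points of $Y$. Then
\begin{equation}\label{eq:stein}
\alpha\,\E[\delta\cdot\phi(Y)]=\E\int (B\eta)\cdot\phi(Y\cup\{\eta\})\,\Xi(d\eta).
\end{equation}
In particular,
\begin{equation}\label{eq:AB}
\alpha x=\E\int\frac{B\eta\cdot A\eta}{1+p\cdot\eta}\,\Xi(d\eta).
\end{equation}
Moreover, $x(\tau\Xi)$ is a smooth function of $\tau\ge0$. With $\E$ referring to the experiment $\tau\Xi$,
\begin{equation}\label{eq:deriv}
\frac{d}{d\tau}x(\tau\Xi)=\E\int\frac{|A\eta|^2}{1+p\cdot\eta}\,\Xi(d\eta).
\end{equation}
\end{lemma}

\begin{proof}
Every polynomial $L$ satisfies the Dirichlet Stein identity (see \cite{GRR})
\[
\alpha\int(\sig-\bs)L\,d\Dir=\int\Lambda(\sig)\nabla L\,d\Dir .
\]
Indeed, for a monomial $L=\prod_a\sig_a^{m_a}$ of degree $M$, we have $(\Lambda(\sig)\nabla L)_a=(m_a-M\sig_a)L$ and $(\alpha+M)\int\sig_aL\,d\Dir=(\frac\alpha k+m_a)\int L\,d\Dir$. Applying the identity to the likelihood gives
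\[
\alpha\delta=\E\bigg[\sum_{\eta\in Y}\frac{\Lambda(\sig)\eta}{1+\sig\cdot\eta}\,\bigg|\,Y\bigg].
\]
The summands are bounded. Take the inner product with $\phi(Y)$ and apply the Mecke formula conditionally on $\sig$. The factor $1+\sig\cdot\eta$ in the intensity cancels the denominator, and we obtain \eqref{eq:stein}. For \eqref{eq:AB} take $\phi=\delta$, and use \eqref{eq:update} and $\int\eta\,\Xi(d\eta)=0$.

Let $x_N$ be the value of $x$ given that there are $N$ points. It does not depend on $\tau$. We have $x(\tau\Xi)=\E x_N$, where $N$ is Poisson with mean $\tau\Xi(\mathcal K)$, so the derivative is $\Xi(\mathcal K)\,\E[x_{N+1}-x_N]$. Given $Y$, an additional point has law proportional to $(1+p\cdot\eta)\,\Xi(d\eta)$. Now expand $|p^\eta-\bs|^2$ using \eqref{eq:update}. The cross term integrates to zero, which leaves \eqref{eq:deriv}.
\end{proof}

\subsection{Symmetrized entropy and skewness}

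\begin{lemma}\label{lem:sub}
The output of every experiment satisfies $\displaystyle\E j(u)\le\int j\Big(\frac{\eta}{\alpha+1}\Big)\,\Xi(d\eta)<\infty$.
\end{lemma}

\begin{proof}
Suppose there are $N$ points. Each factor $\sig\cdot(\mathbf1+\eta)$ of $L$ is a linear form with nonnegative coefficients. So the posterior is a mixture of Dirichlet distributions, and $p_a\ge\alpha/(k(\alpha+N))$. We may therefore use $\phi=(\log p_a)_a$ in \eqref{eq:stein}. Note that $\delta\cdot\phi=j(u)$.

Put $z_a=\E[\sig_a\,(\sig\cdot\eta)\mid Y]/p_a$. Then
\[
(B\eta)_a=p_a(\eta_a-z_a),\qquad \log p_a^\eta=\log p_a+\log(1+z_a)-\log(1+p\cdot\eta).
\]
The term $\log p_a$ contributes nothing, because $B\eta$ is linear in $\eta$. The last term contributes nothing, because the entries of $B\eta$ sum to zero. Hence
\[
\alpha\,\E j(u)=\int\frac1k\sum_a\E\big[kp_a\,(\eta_a-z_a)\log(1+z_a)\big]\,\Xi(d\eta).
\]
The function $z\mapsto(\eta_a-z)\log(1+z)$ has second derivative $-(2+z+\eta_a)/(1+z)^2\le0$ on $(-1,\infty)$. Also $kp_a$ is a probability density, under which $z_a$ has mean $k\E[\sig_a(\sig\cdot\eta)]=\eta_a/(\alpha+1)$. By Jensen's inequality, the $a$th expectation is at most
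\[
\alpha\cdot\frac{\eta_a}{\alpha+1}\log\Big(1+\frac{\eta_a}{\alpha+1}\Big).
\]
This is bounded on $\mathcal K$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:j}
For $v\in\mathcal K$,
\begin{equation}\label{eq:skew}
j(v)\ge\av{v^2}-\tfrac12\av{v^3}+\tfrac13\av{v^2}^2 .
\end{equation}
Moreover,
\begin{align}
j(\la v)&\le\la^2\big((1-\la)\av{v^2}+\la j(v)\big)&&\text{if }\eps>0,\label{eq:jpos}\\
j(\la v)&\le\la^2(1+2|\eps|)\av{v^2}&&\text{if }|\eps|\le\tfrac12.\label{eq:jneg}
\end{align}
\end{lemma}

\begin{proof}
We have
\[
j(v)-\av{v^2}+\tfrac12\av{v^3}=\int_0^1r^2\Big\langle\frac{v^4}{1+rv}\Big\rangle dr .
\]
Since $\av{1+rv}=1$, the Cauchy--Schwarz inequality gives $\av{v^4/(1+rv)}\ge\av{v^2}^2$. This proves \eqref{eq:skew}.

Next, $\la^{-2}j(\la v)=\int_0^1\av{v^2/(1+\la rv)}\,dr$. This is convex in $\la\in[0,1]$, which gives \eqref{eq:jpos}. Finally $|\la v_a|\le|\eps|$, which gives \eqref{eq:jneg}.
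\end{proof}

\section{Nonreconstruction up to the Kesten--Stigum bound}\label{sec:nonrec}

In this section we prove Theorem~\ref{thm:tree}. Constants depend only on $k$.

\subsection{A criterion for contraction}

For an experiment $\Xi$ with $t>0$, define
\[
\Gamma=\frac1t\,\E\int\frac{|\Lambda(p)\eta|^2}{1+p\cdot\eta}\,\Xi(d\eta).
\]

\begin{prop}\label{prop:crit}
Let $t(\Xi)>0$. Suppose that each experiment $\tau\Xi$, $\tau>0$, for which $g\ge s$ satisfies
\begin{equation}\label{eq:Gamma}
\Gamma\le\frac{k-1}{k^2}+\frac{\alpha^2}{2(\alpha+1)}\cdot\frac xk .
\end{equation}
Then $g(\Xi)<s(\Xi)$.
\end{prop}

\begin{proof}
Along the family $\tau\Xi$, regard $g$ as a function of $s=\tau s(\Xi)$. We have $g(0)=0$ and $g\le1$. Since $A=a_0P$ at $\tau=0$, \eqref{eq:deriv} gives $g'(0)=1$. Thus $g/s$ tends to $1$ as $s\to0$ and to $0$ as $s\to\infty$.

Suppose the conclusion fails. Then $g/s$ attains its maximum over $(0,\infty)$, and at a maximizer
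\[
g'=\frac gs=1+r,\qquad r\ge0 .
\]
We work with the experiment at this maximizer and call it $\Xi$ again. For $\R^k$-valued functions of $(Y,\eta)$, define the inner product
\[
[F,F']=\frac1{(k-1)a_0^2t}\,\E\int\frac{F\cdot F'}{1+p\cdot\eta}\,\Xi(d\eta).
\]
Consider the three functions
\[
F_0=a_0(1+p\cdot\eta)\eta,\qquad F_A=A\eta,\qquad F_\Lambda=\Lambda(p)\eta .
\]
We have $\E p=\bs$, $\E\tr A=(k-1)a_0(1-g)$ and $\E\tr\Lambda(p)=(k-1)a_0(\alpha+1-g)$. Therefore
\[
[F_0,F_0]=1,\qquad [F_0,F_A]=1-g,\qquad [F_0,F_\Lambda]=\alpha+1-g .
\]
Equations \eqref{eq:deriv}, \eqref{eq:AB} and \eqref{eq:Gamma} give, in turn,
\[
[F_A,F_A]=g',\qquad [F_\Lambda,F_A]=g'+\frac{\alpha g}s,\qquad [F_\Lambda,F_\Lambda]\le(\alpha+1)^2+\frac{\alpha^2g}2 .
\]
Let $\tilde F_A$ and $\tilde F_\Lambda$ be the components orthogonal to $F_0$, and put $z=2-g>0$. Then
\[
[\tilde F_A,\tilde F_A]=r+gz,\qquad [\tilde F_\Lambda,\tilde F_A]=(1+\alpha)r+g(\alpha+z),\qquad [\tilde F_\Lambda,\tilde F_\Lambda]\le g\Big(\frac{\alpha^2}2+2\alpha+z\Big).
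\]
Expanding, we find
\[
[\tilde F_\Lambda,\tilde F_A]^2-[\tilde F_A,\tilde F_A][\tilde F_\Lambda,\tilde F_\Lambda]\ \ge\ (1+\alpha)^2r^2+rg\Big(\frac{3\alpha^2}2+2\alpha z+z\Big)+\frac{\alpha^2g^3}2\ >\ 0 .
\]
This contradicts the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Estimating $\Gamma$}

For $p$ in the interior of $\Delta$, write $\delta=p-\bs$ and $\Lambda=\Lambda(p)$, and put
\[
y=|\delta|^2,\qquad \delta_3=\sum_a\delta_a^3,\qquad N=\|\Lambda\|_{\rm op},\qquad \Omega=\sum_a\delta_a|\Lambda e_a|^2 .
\]
For $k\ge3$ let $\kappa=\frac{k-1}{k-2}$. Gershgorin's theorem gives $N\le\frac12$. Expanding $\|\Lambda\|^2=|p|^2-2\sum_ap_a^3+|p|^4$ around $\bs$ gives
\begin{equation}\label{eq:HS}
\|\Lambda\|^2=\frac{k-1}{k^2}+\frac{k-4}{k}\,y-2\delta_3+y^2 .
\end{equation}
The following elementary lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:elem}
We have $0\le\Omega\le2y$. If $k\ge4$, then also
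\begin{align}
N^2y&\le\Omega+\tfrac13y^2,\label{eq:S1}\\
N^2y&\le\tfrac23\kappa\,\Omega+\tfrac{k-1}9y^2.\label{eq:S2}
\end{align}
\end{lemma}

Let $v$ be a nonzero symmetric random vector in $\mathcal K$, and write
\[
V=\E\av{v^2},\qquad T=\E\av{v^3},\qquad Q=\E\av{v^2}^2 .
\]
We have $\av{v^2}\le k-1$ and $\av{v^2}^2=\av{(1+v)v}^2\le\av{(1+v)v^2}$. Hence
\begin{equation}\label{eq:mom}
Q\le(k-1)V,\qquad |T|\le(k-1)V,\qquad T\ge Q-V .
\end{equation}
If $\Xi$ is a multiple of $\Law(\theta v)$, then $\Gamma=\E\,\gamma(p)$, where
\[
\gamma(p)=\frac{k-1}{kV}\,\E_v\frac{|\Lambda v|^2}{1+\theta\,\delta\cdot v}.
\]

\begin{lemma}\label{lem:gamma}
\begin{enumerate}
\item[(a)] If $|\eps|\le\frac12$, then $\gamma(p)\le\|\Lambda\|^2+C|\eps|y$.
\item[(b)] Suppose $0<\eps\le1$ and $T\ge\frac23Q$. Then $\gamma(p)\le\|\Lambda\|^2+\frac13y^2$ if $k\ge4$, and $\gamma(p)\le\|\Lambda\|^2+\frac14y$ if $k=3$.
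\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta=\delta\cdot v=p\cdot v\in[-1,k-1]$. By symmetry,
\begin{equation}\label{eq:three}
\E_v|\Lambda v|^2=\frac{kV}{k-1}\|\Lambda\|^2,\qquad
\E_v|\Lambda v|^2\zeta=\frac{k^2\,T\,\Omega}{(k-1)(k-2)},\qquad
\E_v|\Lambda v|^2\zeta^2\le\frac{k^2QN^2y}{k-1}.
\end{equation}
For $k=2$ the middle quantity is zero. For $k\ge3$, the middle formula uses
\[
\E v_1^3=T,\qquad \E v_1^2v_2=-\frac{T}{k-1},\qquad \E v_1v_2v_3=\frac{2T}{(k-1)(k-2)} .
\]
These imply that $\E(b\cdot v)^2(\delta\cdot v)=\frac{k^2T}{(k-1)(k-2)}\sum_ab_a^2\delta_a$ for every $b\perp\mathbf1$, and we sum this over the rows $b$ of $\Lambda$. The last bound in \eqref{eq:three} uses $|\Lambda v|\le N|v|$ and $\E|v|^2vv^{\sf T}=\frac{k^2Q}{k-1}P$.

We will use the identity
\[
\frac1{1+\theta\zeta}=1-\theta\zeta+\frac{\theta^2\zeta^2}{1+\theta\zeta}.
\]
In case (a) the last term is at most $2\theta^2\zeta^2$. The claim then follows from \eqref{eq:mom}, \eqref{eq:three} and $0\le\Omega\le2y$.

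In case (b) we have $0<\theta\le\frac1k$ and $\zeta\ge-1$, so the last term is at most $\theta\zeta^2/(k-1)$. By \eqref{eq:three},
\[
\gamma(p)\le\|\Lambda\|^2+\eps\cdot\frac{QN^2y-\kappa T\Omega}{(k-1)V}.
\]
For $k=3$ we drop the term $\kappa T\Omega\ge0$, and use $Q\le(k-1)V$ and $N\le\frac12$. For $k\ge4$ it suffices to show that
\begin{equation}\label{eq:goal}
QN^2y\le\kappa T\Omega+\tfrac13(k-1)Vy^2 .
\end{equation}
If $Q\le3V$, multiply \eqref{eq:S2} by $Q$ and use $T\ge\frac23Q$.

Otherwise $3V<Q\le(k-1)V$. We can then write $V=b_1+b_2$ and $Q=(k-1)b_1+3b_2$ with $b_1,b_2\ge0$. Adding $(k-1)b_1$ times \eqref{eq:S1} to $3b_2$ times \eqref{eq:S2} gives
\[
QN^2y\le\kappa\big((k-2)b_1+2b_2\big)\Omega+\tfrac13(k-1)Vy^2 .
\]
Since $(k-2)b_1+2b_2=Q-V\le T$, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tree}}

\begin{proof}
Suppose that $g_\ell$ does not tend to zero. Let $v$ and $\Xi=d\Law(\theta v)$ be as in Lemma~\ref{lem:fixed}. Then $V>0$ and $s(\Xi)=d\la^2g(\Xi)\le g(\Xi)$. We verify the hypothesis of Proposition~\ref{prop:crit}, which gives a contradiction.

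Let $u$ be the output of an experiment $\tau\Xi$ with $g\ge s$. By \eqref{eq:norm},
\begin{equation}\label{eq:touch}
\tau d\la^2V=\frac{(k-1)s}{\alpha+1}\le\E\av{u^2}.
\end{equation}
Since $\av{u^2}=ky$ and $\av{u^3}=k^2\delta_3$, inequality \eqref{eq:skew} gives
\begin{equation}\label{eq:skewu}
\E\big[\tfrac43y^2-2\delta_3\big]\le\frac4{k^2}\,\E\big[j(u)-\av{u^2}\big].
\end{equation}

\textit{The case $0<\eps\le1$.} The output of $\Xi$ has the law of $v$. So Lemma~\ref{lem:sub}, \eqref{eq:jpos} and $d\la^2\le1$ give
\[
\E j(v)\le d\,\E j(\la v)\le(1-\la)V+\la\,\E j(v).
\]
As $\E j(v)<\infty$ and $\la<1$, it follows that $\E j(v)\le V$. Then \eqref{eq:skew} gives $T\ge\frac23Q$. For $k=2$ this is already a contradiction, since $T=0$ and $Q>0$.

Let $k\ge3$. By Lemma~\ref{lem:sub}, \eqref{eq:jpos} and \eqref{eq:touch},
\[
\E j(u)\le\tau d\,\E j(\la v)\le\tau d\la^2V\le\E\av{u^2}.
\]
So the left side of \eqref{eq:skewu} is at most zero. Lemma~\ref{lem:gamma}(b) and \eqref{eq:HS} now give
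\[
\Gamma\le\frac{k-1}{k^2}+(k-4)\frac xk\quad\text{if }k\ge4,\qquad\qquad \Gamma\le\frac29-\frac x3+\frac x4\quad\text{if }k=3 .
\]
Since $k\le k_c(\alpha)$, both bounds imply \eqref{eq:Gamma}.

\textit{The case $-\frac12\le\eps<0$.} By Lemma~\ref{lem:sub}, \eqref{eq:jneg} and \eqref{eq:touch}, we have $\E j(u)\le(1+2|\eps|)\E\av{u^2}$. So the left side of \eqref{eq:skewu} is at most $8|\eps|x/k$. Lemma~\ref{lem:gamma}(a) and \eqref{eq:HS} give
\[
\Gamma\le\frac{k-1}{k^2}+(k-4+C|\eps|)\frac xk .
\]
If $k<k_c(\alpha)$, this implies \eqref{eq:Gamma} for all sufficiently small $|\eps|$.
\end{proof}

\section{Expansion of the magnetization}\label{sec:expansion}

In this section we prove Theorem~\ref{thm:side}. Recall the constant $K$ from \eqref{eq:heur}.

\begin{lemma}\label{lem:expand}
Every experiment satisfies $g\ge s/(1+s)$. Suppose that $\Xi(\mathcal K)\le M$, and let $H=\int|\eta|^4\,\Xi(d\eta)$. Then, for every $b>0$,
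\begin{align}
g&\ge s+(K-1)s^2-C\big(s^{3/2}H^{1/2}+s^3\big),\label{eq:second}\\
\E|u|^4&\le\frac{(1+b)H}{(\alpha+1)^4}+C_b\,s^2.\label{eq:fourth}
\end{align}
Here $C$ depends on $k,\alpha,M$, and $C_b$ depends also on $b$.
\end{lemma}

\begin{proof}
Let $X=\sig-\bs$, and list the points of $Y$ as $\eta^1,\dots,\eta^m$. With $\circ$ denoting the coordinatewise product, define
\[
W_1=\sum_i\eta^i,\qquad W_2=\sum_{i\ne i'}P(\eta^i\circ\eta^{i'}).
\]
Every square integrable function $W$ of $Y$ satisfies $x\ge2\E[X\cdot W]-\E|W|^2$.

Given $\sig$, the intensity is $(1+X\cdot\eta)\,\Xi(d\eta)$, and its first moment is $tX$. Hence
\[
\E[X\cdot W_1]=(k-1)s,\qquad \E|W_1|^2=(k-1)t(1+s).
\]
Taking $W=a_0W_1/(1+s)$ gives $g\ge s/(1+s)$.

Now assume that $\Xi(\mathcal K)\le M$. Then $t=O(1)$ and $H=O(t)$. Put $H_3=\int|\eta|^3\,\Xi(d\eta)=O(\sqrt{tH})$. The third central moment of the Beta distribution gives
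\[
\E[X\cdot W_2]=t^2\,\E\sum_aX_a^3=\frac{2(k-1)(k-2)a_0}{k(\alpha+2)}\,t^2 .
\]
To compute second moments, group the terms according to which points coincide. Terms linear in $X$ have mean zero, so
\begin{align*}
\E[W_1\cdot W_2]&=2t\,\E\int\eta\cdot(\eta\circ X)\,(1+X\cdot\eta)\,\Xi(d\eta)+O(t^3)=O(tH_3+t^3),\\
\E|W_2|^2&=2\,\E\iint|P(\eta\circ\eta')|^2(1+X\cdot\eta)(1+X\cdot\eta')\,\Xi(d\eta)\,\Xi(d\eta')+O(t^3)\\
&=\frac{2(k-1)(k-2)}{k}\,t^2+O(H_3^2+t^3).
\end{align*}
Taking $W=\frac{a_0}{1+s}W_1+\frac{a_0}{\alpha+2}W_2$ gives
\[
g\ge\frac s{1+s}+Ks^2-O(tH_3+H_3^2+t^3),
\]
which implies \eqref{eq:second}.

For \eqref{eq:fourth}, let $q=\sum_{i\ne i'}|\eta^i||\eta^{i'}|$. Expanding the product $L$ shows that
\[
\int L\,d\Dir=1+O(C^mq),\qquad \int XL\,d\Dir=a_0W_1+O(C^mq).
\]
The second integral is $\delta$ times the first, and $|\delta|\le1$. Therefore
\[
\Big|u-\frac{W_1}{\alpha+1}\Big|\le C^mq .
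\]
The law of $Y$ has density at most $k^m$ with respect to the Poisson process of intensity $\Xi$. Also $q^4\le C^m\sum_{i\ne i'}|\eta^i|^2|\eta^{i'}|^2$. The Mecke formula thus gives $\E(C^mq)^4=O(t^2)$.

Finally, $\E|W_1|^4=H+O(t^2)$. Indeed, the terms in which all four points coincide contribute $H$. Every other pattern contributes a product of at least two integrals, each of order $t$. Combining these estimates proves \eqref{eq:fourth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:side}]
Let $v$ and $\Xi$ be as in Lemma~\ref{lem:fixed}. Then $g=g_\infty(d,h)$ and $s=d\la^2g+h/(\alpha+1)$. Since $s>0$ and $g\ge s/(1+s)$, we have $g>0$ and $g\ge d\la^2g/(1+d\la^2g)$. This gives the first claim.

Now let $K>1$, $h\le1$ and $\beta=1-d\la^2\in[0,\frac12]$. The mass of $\Xi$ is at most $\la^{-2}+1$, and
\begin{equation}\label{eq:gs}
g-s=\beta g-\frac h{\alpha+1},\qquad \frac g2\le s\le g+h .
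\end{equation}
We have $H\le d\theta^4\E|v|^4+Ch$, so \eqref{eq:fourth} gives
\[
\E|v|^4\le(1+b)\,d\la^4\,\E|v|^4+C_b(h+s^2).
\]
Since $d\la^4\le\la^2<1$, a small choice of $b$ yields $H\le C(h+s^2)$. From $g\ge s-s^2$ and \eqref{eq:gs} we get $h\le C(\beta+s)s$. Hence $H\le C(\beta+s)s$, and \eqref{eq:second} becomes
\[
\beta g-\frac h{\alpha+1}\ge\big(K-1-C\sqrt{\beta+s}-Cs\big)s^2 .
\]
Choose $c_1\in(0,\frac12)$ so that the bracket is at least $(K-1)/2$ whenever $\beta,h,g\le c_1$. In that case
\[
\beta g\ge\frac h{\alpha+1}+\frac{K-1}8\,g^2\ge c_2\,g\sqrt h
\]
for a constant $c_2>0$, so that $\beta\ge c_2\sqrt h$. Take $0<c<\min(c_1,c_2)$. If $h\le c$ and $\beta\le c\sqrt h$, we must then have $g>c_1$.
\end{proof}

\section{Coupling the block model to the broadcast model}\label{sec:graph}

In this section we prove Theorems~\ref{thm:transfer1} and~\ref{thm:transfer2}. Write
\[
X_i=\sig_i-\bs,\qquad \rho_{ij}=X_i\cdot X_j=\sig_i\cdot\sig_j-\frac1k,\qquad M_n(d)=\E\big(\E[\rho_{12}\mid G]\big)^2 .
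\]
Deleting edges independently lowers $d$ and leaves the other parameters unchanged, so $M_n$ is nondecreasing in $d$.

We use the standard local approximation of inhomogeneous random graphs \cite{BJR}. For fixed $\ell$, the labelled depth-$\ell$ neighborhoods of the vertices $1$ and $2$ converge in total variation to two independent copies of the first $\ell$ generations of the broadcast model. The offspring law is Poisson$(d)$ for every label, because $\int f(\sig,\sig')\Dir(d\sig')=1$.

The next lemma is the analogue of known equivalences for discrete labels \cite{MSS,MSS2}.

\begin{lemma}\label{lem:two}
Weak recovery is possible if and only if $M_n(d)$ does not tend to zero.
\end{lemma}

\begin{proof}
For an estimator $\hat\sig$, let $R=\frac1n\sum_iX_i(\hat\sig_i-\bs)^{\sf T}$. Then $\ov(\hat\sig)=\max_\Pi\tr(\Pi R)$ and $\|R\|\le1$. The rows and columns of $R$ sum to zero. So for uniform $\Pi$, the variable $Z=\tr(\Pi R)$ has mean zero and variance $\|R\|^2/(k-1)$. Since $|Z|\le\sqrt k\,\|R\|$ and $\E_\Pi Z^2\le\max Z\cdot|\min Z|$, we obtain
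\[
\frac{\|R\|}{(k-1)\sqrt k}\le\ov(\hat\sig)\le\sqrt k\,\|R\| .
\]
For every estimator,
\[
\E\|R\|^2=\frac1{n^2}\sum_{i,j}\E\big[\rho_{ij}\,(\hat\sig_i-\bs)\cdot(\hat\sig_j-\bs)\big]\le\frac1n+\sqrt{M_n}.
\]
If $\hat\sig$ is a sample from the posterior, the same formula gives $\E\|R\|^2\ge(1-\frac1n)M_n$. These bounds prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer1}]
We use an approximate Markov property, as in \cite{MNS}. Fix $\ell\ge1$. Let $J$ be the set of vertices at distance less than $\ell$ from vertex $1$. Let $\mathcal G$ be generated by $G$ and the labels outside $J$.

With probability $1-o(1)$, the ball of radius $\ell$ around vertex $1$ is a tree with at most $\log n$ vertices, $2\notin J$, and $|\sum_{j\notin J}X_j|\le n^{2/3}$. Given $\mathcal G$, the labels in $J$ have density proportional to
\[
\prod_{\text{edges meeting }J}f(\sig_i,\sig_j)\prod_{\text{non-edges meeting }J}\Big(1-\frac dnf(\sig_i,\sig_j)\Big)
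\]
with respect to $\Dir^{\otimes J}$. On the event above, the logarithm of the second product is
\[
-\frac dn\sum_{i\in J}\sum_{j\notin J}(1+\eps X_i\cdot X_j)+O\Big(\frac{\log^2n}n\Big)=-d|J|+o(1),
\]
uniformly over the labels in $J$. The first product is the posterior density on the tree. Hence $\E[X_1\mid\mathcal G]$ is within $o(1)$ of the posterior mean computed on the tree.

When $2\notin J$, the vector $X_2$ is $\mathcal G$-measurable. It follows that
\[
M_n\le\E\big|\E[X_1\mid\mathcal G]\big|^2+o(1)=(k-1)a_0g_\ell+o(1).
\]
Let $\ell\to\infty$ and apply Lemma~\ref{lem:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer2}]
This is an area argument in the spirit of \cite{MMU}. The differentiation with respect to $d$ is standard; see for example \cite{MSS2}.

Give the vertices of $G$ side information $\mathsf S$ of strength $h\ge0$. Let $I_n(d,h)$ be the mutual information between the labels and $(G,\mathsf S)$, divided by $n$. Then
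\begin{equation}\label{eq:I}
I_n(d,0)\le I_n(d,h),\qquad I_n(0,0)=0,\qquad I_n(0,h)\le h\log k .
\end{equation}
Let $G^-$ be the graph with the status of the pair $\{1,2\}$ hidden. Put
\[
f_{12}=f(\sig_1,\sig_2),\qquad \hat f_h=\E[f_{12}\mid G^-,\mathsf S],\qquad m_n(d,h)=\eps^{-2}\,\E(\hat f_h-1)^2 .
\]

Give each pair of vertices its own degree parameter. By the chain rule, the parameter $d_{12}$ enters the mutual information only through the term
\[
\E\big[\mathsf h(d_{12}\hat f_h/n)-\mathsf h(d_{12}f_{12}/n)\big],
\]
where $\mathsf h$ is the binary entropy. Differentiate, use $\E\hat f_h=\E f_{12}=1$, and sum over all pairs. With $\varphi(z)=z\log z-z+1$, this gives
\[
\partial_dI_n(d,h)=\tfrac12\big(\E\varphi(f_{12})-\E\varphi(\hat f_h)\big)+O(1/n),
\]
uniformly in $0<d\le d_1$. We have $\hat f_h\in[0,k]$, and on this interval $(z-1)^2/(2k)\le\varphi(z)\le(z-1)^2$. Integrating in $d$ and using \eqref{eq:I}, we obtain
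\begin{equation}\label{eq:area}
\eps^2\int_0^{d_1}m_n(d,0)\,dd\ \ge\ \frac{\eps^2}{2k}\int_0^{d_1}m_n(d,h)\,dd-2h\log k-o(1).
\end{equation}

We bound $m_n(d,h)$ from below by a local estimator. For $i=1,2$, let $\hat X_i$ be the posterior mean of $X_i$ on the tree, computed from the depth-$\ell$ neighborhood of $i$ in $G^-$ and its samples at depths less than $\ell$. Set $\hat X_i=0$ if this neighborhood is not a tree. By local convergence and symmetry, both $\E[\rho_{12}\,\hat X_1\cdot\hat X_2]$ and $\E(\hat X_1\cdot\hat X_2)^2$ tend to $(k-1)a_0^2g_\ell(d,h)^2$. Applying the Cauchy--Schwarz inequality and letting $\ell\to\infty$ gives
\[
\liminf_n m_n(d,h)\ge(k-1)a_0^2\,g_\infty(d,h)^2 .
\]

Take $C=4k\log k/(\eps^2(k-1)a_0^2)$. By the hypothesis, Fatou's lemma and \eqref{eq:area},
\[
\liminf_n\int_0^{d_1}m_n(d,0)\,dd=2c\qquad\text{for some }c>0 .
\]
Since $m_n(d,0)\le M_n(d)\le1$ and $M_n$ is nondecreasing, we get $\liminf_nM_n(d_1-c)\ge c/d_1$. By Lemma~\ref{lem:two}, weak recovery is possible at degree $d_1-c$.
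\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:elem}}\label{app}

Let $S=|p|^2=y+\frac1k$ and $m_a=|\Lambda e_a|^2=p_a^2(1+S-2p_a)$.

\medskip
\noindent\textit{The bounds $0\le\Omega\le2y$.} For $a\ne b$, put $w=p_a+p_b$ and $S'=p_a^2+p_b^2\le S$. Then $m_a-m_b=(p_a-p_b)\,\omega_{ab}$, where $\omega_{ab}=w(1+S)-w^2-S'$. We have
\[
0\le(1-w)(w-S')\le\omega_{ab}\le2 .
\]
The bounds follow, because $\Omega=\frac1k\sum_{a<b}(p_a-p_b)^2\omega_{ab}$ and $y=\frac1k\sum_{a<b}(p_a-p_b)^2$.

\medskip
\noindent\textit{A lower bound for $\Omega$.} Let $k\ge4$. We claim that
\begin{equation}\label{eq:Omega}
\Omega\ge y\|\Lambda\|^2-c_ky^2,\qquad\text{where }c_4=\tfrac9{32}\text{ and }c_k=\tfrac16\text{ for }k\ge5 .
\end{equation}
We have $\|\Lambda\|^2=\sum_am_a$ and $\delta_a-y=p_a-S$. So $\Omega-y\|\Lambda\|^2$ is the covariance of $p_a$ and $p_a(1+S-2p_a)$ when $a$ is drawn from $p$. That is,
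\begin{equation}\label{eq:pairs}
\Omega-y\|\Lambda\|^2=\sum_{a<b}p_ap_b(p_a-p_b)^2(1+S-2p_a-2p_b).
\end{equation}
Assume that $p_1$ is the largest entry. If $a,b\ne1$, then $w=p_a+p_b\le\frac23$ and $S\ge\frac34w^2$. Hence
\[
1+S-2w\ge\big(1-\tfrac w2\big)\big(1-\tfrac{3w}2\big)\ge0 .
\]
So only the pairs $(1,b)$ can contribute negatively to \eqref{eq:pairs}. For such a pair put
\[
r=\delta_1+\delta_b,\qquad D=\frac{kr^2}{2(k-2)},\qquad \mu=\frac{2(k-2)}{k-3}.
\]
The other $k-2$ entries of $\delta$ sum to $-r$, so $y\ge\frac12(p_1-p_b)^2+D$. Also
\[
2p_1+2p_b-1-S=2r-\frac{k-3}k-y\le\frac{kr^2}{k-3}-y=\mu D-y .
\]
Therefore
\[
(p_1-p_b)^2\,(2p_1+2p_b-1-S)_+\le2(y-D)(\mu D-y)_+\le\frac{(\mu-1)^2}{2\mu}\,y^2,
\]
where the last step maximizes over $D$. Since $\sum_{b\ne1}p_1p_b\le\frac14$, the sum \eqref{eq:pairs} is at least $-\frac{(\mu-1)^2}{8\mu}y^2$. We have $\mu=4$ for $k=4$ and $2<\mu\le3$ for $k\ge5$. This proves \eqref{eq:Omega}.

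\medskip
\noindent\textit{Proof of \eqref{eq:S1} and \eqref{eq:S2}.} Inequality \eqref{eq:S1} follows from \eqref{eq:Omega}, because $N\le\|\Lambda\|$ and $c_k<\frac13$. For $k=4$, \eqref{eq:S2} is the same inequality. So let $k\ge5$.

The $k-1$ eigenvalues of $\Lambda$ on $\mathbf1^\perp$ have mean $\nu=(1-S)/(k-1)$. The sum of their squared deviations from $\nu$ is $E=\|\Lambda\|^2-(k-1)\nu^2$. Hence
\[
N\le\nu+\sqrt{E/\kappa}.
\]
Since $\sum_ap_a^3\ge S^2$, we have $\|\Lambda\|^2\le S(1-S)$. Thus $E\le\frac{k}{k-1}(1-S)\,y\le y$. By \eqref{eq:Omega},
\[
\tfrac23\kappa\,\Omega+\tfrac{k-1}9y^2\ \ge\ y\Big(\tfrac23\kappa\|\Lambda\|^2+\tfrac{k-1-\kappa}9\,y\Big)\ \ge\ y\,(\gamma_1\nu^2+\gamma_2E),
\]
where $\gamma_1=\frac23\kappa(k-1)$ and $\gamma_2=\frac19(k-1+5\kappa)$. The Cauchy--Schwarz inequality gives
\[
N^2\le\Big(\frac1{\gamma_1}+\frac1{\kappa\gamma_2}\Big)(\gamma_1\nu^2+\gamma_2E).
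\]
Now $\kappa(k-1)=k+\frac1{k-2}$, so $\gamma_1\ge\frac{10}3$. Also $\kappa^2\ge1+\frac2{k-2}$, so
\[
9\kappa\gamma_2\ge7+(k-2)+\frac{11}{k-2}\ge7+2\sqrt{11}>13 .
\]
Since $\frac3{10}+\frac9{13}<1$, we conclude that $N^2\le\gamma_1\nu^2+\gamma_2E$. This proves \eqref{eq:S2}. \qed

\end{document}
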